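\documentclass{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Genericity Problem}[section]

\title[The two-matrix model with real analytic potentials]
{The two-matrix model with real analytic potentials: finitely many cuts and generic regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limiting eigenvalue densities of the Hermitian two-matrix model with real analytic potentials are supported on finitely many intervals. We then prove that, for an open and dense set of potentials, both densities are positive inside these intervals and vanish like a square root at every endpoint. No convexity, symmetry or one-cut assumption is made.
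\end{abstract}

\maketitle

\section{Introduction}
\subsection{Coupled Random Matrices}

Let two $n\times n$ Hermitian matrices $A$ and $B$ be drawn from the probability measure
\begin{equation}\label{model}
\frac{1}{Z_n}\,e^{-n\Tr\left(V(A)+W(B)-AB\right)}\,dA\,dB ,
\end{equation}
where $dA$ and $dB$ are Lebesgue measures and $Z_n$ is the normalizing constant. The potentials $V$ and $W$ are real analytic on $\R$ and satisfy
\begin{equation}\label{growth}
\liminf_{|x|\to\infty}\frac{V(x)}{x^2}>1,\qquad \liminf_{|y|\to\infty}\frac{W(y)}{y^2}>1 .
\end{equation}
A nonzero coupling constant in front of $AB$ can be removed by rescaling $B$. Thus all real analytic potentials of superquadratic growth are allowed, at every coupling.

The model goes back to Itzykson and Zuber \cite{IZ} and Mehta \cite{Me}. The eigenvalue distributions of $A$ and $B$ have limits $\mu$ and $\nu$ as $n\to\infty$, and our subject is the shape of these two measures. We call a measure \emph{regular} if it has a continuous density $\rho$ such that
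\begin{enumerate}
\item[(a)] the set $\{\rho>0\}$ is a finite union of bounded open intervals with disjoint closures;
\item[(b)] at each endpoint $e$, the ratio $\rho(x)/|x-e|^{1/2}$ has a finite positive limit as $x\to e$ from inside the interval.
\end{enumerate}

For a single matrix with a real analytic potential there are two basic theorems. Deift, Kriecherbauer and McLaughlin \cite{DKM} proved that the limiting measure is supported on finitely many intervals, or ``cuts''. Kuijlaars and McLaughlin \cite{KM} proved that it is regular for generic potentials. Together they show that the regular case of the asymptotic analysis in \cite{DKMVZ} is the typical one. Colombo and Figalli \cite{CF} have since treated genericity for potentials of finite smoothness.

Much less is known for two matrices. Guionnet \cite{Gu}, building on her work with Zeitouni \cite{GZ} and on Matytsin's formula \cite{Ma}, characterized $(\mu,\nu)$ by a variational problem. For polynomial potentials, the loop equations give an algebraic curve for the Cauchy transform of $\mu$. This was found by Staudacher \cite{St} and developed by Eynard \cite{Ey}; see \cite{Ku} for recent work on loop equations, and \cite{EM,BEH} for the related biorthogonal polynomials. A complete asymptotic analysis was carried out by Duits and Kuijlaars \cite{DK}, Mo \cite{Mo}, and Duits, Kuijlaars and Mo \cite{DKMo}, when $V$ is an even polynomial and $W$ is an even quartic. Regularity appears there as a hypothesis. It can fail in ways that are impossible for one matrix: Duits and Geudens \cite{DG} studied a density with a square root zero in the interior of its support.

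Here we prove two-matrix versions of both basic theorems. To our knowledge, the first is new for non-polynomial potentials, and the second was not known for any class of potentials in which the degrees of both $V$ and $W$ are unrestricted. The paper proceeds as follows.
\begin{enumerate}
\item In Section \ref{sec:limit} we identify the limit $(\mu,\nu)$, bound its response to a change of potential, and derive the loop equations.
\item In Section \ref{sec:curve} we show that near every real point the Cauchy transform of $\mu$ solves a polynomial equation with analytic coefficients. It follows that $\mu$ and $\nu$ have finitely many cuts (Theorem \ref{thm:finite}).
\item In Section \ref{sec:poly} we compute how the algebraic curve of a polynomial model responds to a perturbation of $V$.
\item In Section \ref{sec:problem} we state the genericity problem, and find a dense set of potentials at which no small perturbation splits a zero of the discriminant.
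\item In Section \ref{sec:regular} we prove that $\mu$ is regular at and near these potentials.
\item In Section \ref{sec:results} we conclude that $\mu$ and $\nu$ are both regular for an open and dense set of pairs $(V,W)$ (Theorem \ref{thm:main}).
\end{enumerate}

{\bf Remark:} The proof in \cite{KM} uses the monotone growth of the equilibrium measure with its total mass. We use no monotonicity. Instead we show that a singular point which survived all small perturbations would make a certain residue functional bounded with respect to logarithmic energy. We then test this functional on the potential of a point charge approaching the singular point. The energy bound allows only logarithmic growth, while the functional grows like a power.

\section{Large $n$ analysis of the measure (\ref{model})}\label{sec:limit}

\subsection{Reduction to a bounded interval}
By (\ref{growth}) there are constants $\varepsilon>0$ and $C_0$ such that
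\begin{equation}\label{confine}
V(x),\,W(x)>(1+\varepsilon)x^2-C_0\ \ \text{for all }x,\qquad V(x),\,W(x)<C_0\ \ \text{for }|x|\le1 .
\end{equation}
The eigenvalues $x_i$ of $A$ and $y_j$ of $B$ have joint density proportional to
\begin{equation}\label{jpdf}
\mathcal I_n(x,y)\prod_{i<j}(x_i-x_j)^2(y_i-y_j)^2\prod_i e^{-nV(x_i)-nW(y_i)},\qquad
\mathcal I_n(x,y)=\int e^{n\Tr(\diag(x)\,u\diag(y)\,u^*)}\,du ,
\end{equation}
where $du$ is Haar measure on the unitary group.

\begin{lemma}\label{lem:tail}
There is $L_0=L_0(\varepsilon,C_0)$ with the following property. Let $K$ be $\R$ or an interval $[-L,L]$ with $L>L_0$. Let $V,W$ be continuous and satisfy (\ref{confine}) on $K$, and normalize (\ref{model}) on the matrices with spectrum in $K$. Then $\max(\|A\|,\|B\|)>L_0$ with probability at most $e^{-n}$.
\end{lemma}

{\bf Proof}

Suppose that $R=|x_1|\ge1$ is the largest modulus among the $2n$ eigenvalues. Let $p(t)$ be the joint density with $x_1$ replaced by $t$. Since $|\partial_{x_1}\log\mathcal I_n|\le n\max_j|y_j|\le nR$, we have for $|t|\le1$
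\[
p(x_1)\prod_{j\ge2}(t-x_j)^2\le (2R)^{2n}\,e^{n(R(R+1)-V(x_1)+V(t))}\,p(t).
\]
The square of a monic polynomial of degree $n-1$ has integral at least $4^{-n}$ over $[-1,1]$, the minimum being attained by the monic Legendre polynomial. Hence
\[
p(x_1)\le e^{-n(\varepsilon R^2-R-2C_0-2\log 4R)}\int_{-1}^1p(t)\,dt\le e^{-nR}\int_{-1}^1p(t)\,dt
\]
for $R\ge L_0$, if $L_0\ge3$ is large enough. Integrating over all variables and summing over the $2n$ choices of the largest eigenvalue gives the bound $4e^{-nL_0}\le e^{-n}$. $\Box$

\medskip
Fix any $L>L_0$ and put $K=[-L,L]$. Let $\Omega$ be the interior of an ellipse with foci $\pm L$, so thin that $V$ and $W$ are analytic near $\overline\Omega$. Let $\mathcal A$ be the real Banach space of functions that are continuous on $\overline\Omega$, analytic in $\Omega$ and real on $\Omega\cap\R$, with the supremum norm. Real polynomials are dense in $\mathcal A$. Our space of potentials is the open set
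\[
\mathcal U=\{\bV=(V,W)\in\mathcal A\times\mathcal A:\ \text{(\ref{confine}) holds on }K\}.
\]
To each pair in $\mathcal U$ we attach the model (\ref{model}) restricted to spectra in $K$. For a pair that satisfies (\ref{confine}) on all of $\R$, this restriction changes the measure by at most $e^{-n}$ in total variation.

\subsection{The limiting measures}
Let $\mathcal E(\mu)=-\iint\log|a-a'|\,d\mu(a)\,d\mu(a')$. If $\sigma$ is the difference of two probability measures of finite energy on $K$, then \cite[Chapter 6]{De}
\[
\|\sigma\|^2:=\mathcal E(\sigma)=\int_0^\infty\Big|\int e^{-ita}\,d\sigma(a)\Big|^2\,\frac{dt}{t}.
\]
For a real or complex function $U$ on $K$, let $[U]$ be the least constant such that $|\int U\,d\sigma|\le[U]\,\|\sigma\|$ for all such $\sigma$. Extending $U$ to a compactly supported function and using Fourier inversion and the Cauchy--Schwarz inequality, we get $[U]\le C\|U\|_{C^1(K)}$.

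For $\im z>0$ we have $(z-a)^{-1}=-i\int_0^\infty e^{it(z-a)}dt$, so the Cauchy--Schwarz inequality also gives $[(z-\cdot)^{-1}]\le(2\im z)^{-1}$. Integration along a vertical segment yields
\begin{equation}\label{logbound}
[\,\log(x_0+is-\cdot\,)\,]\le C+\tfrac12\log(1/s),\qquad x_0\in K,\quad 0<s\le1 .
\end{equation}

We use three published results.
\begin{itemize}
\item[A.] (\cite{BG}; see \cite{HP} for an interval.) Under the density proportional to $\prod_{i<j}(x_i-x_j)^2$ on $K^n$, the empirical measure satisfies a large deviation principle with speed $n^2$ and rate function $\mathcal E-\min\mathcal E$.
\item[B.] (\cite{GZ}.) If the empirical measures of $x,y\in K^n$ converge to $\mu,\nu$, then $n^{-2}\log\mathcal I_n(x,y)$ converges to a limit $I(\mu,\nu)$.
\item[C.] (Matytsin's formula, \cite{GZ,Gu}.) If $\mu$ and $\nu$ have finite energy, then
\[
I(\mu,\nu)=\tfrac12\Big(\mathcal E(\mu)+\mathcal E(\nu)+\int a^2d\mu+\int b^2d\nu-S(\mu,\nu)\Big)+\text{const}.
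\]
Here $S(\mu,\nu)$ is the infimum of $\int_0^1\!\int(m^2/\varrho+\pi^2\varrho^3/3)\,dx\,dt$ over weak solutions of $\partial_t\varrho+\partial_xm=0$ that join $\mu$ to $\nu$. In particular, $S$ is convex.
\end{itemize}

\begin{lemma}\label{lem:limit}
For each $\bV\in\mathcal U$, the empirical eigenvalue measures of $A$ and $B$ converge in probability to measures $\mu$ and $\nu$ of finite energy supported in $[-L_0,L_0]$. If $\hat\mu,\hat\nu$ belong to a second pair $(\hat V,\hat W)\in\mathcal U$, then
\begin{equation}\label{lipschitz}
\big(\|\hat\mu-\mu\|^2+\|\hat\nu-\nu\|^2\big)^{1/2}\le[\hat V-V]+[\hat W-W].
\end{equation}
\end{lemma}

{\bf Proof}

The partial derivatives of $\log\mathcal I_n$ are bounded by $nL$. So $n^{-2}\log\mathcal I_n$ is $L$-Lipschitz in each empirical measure for the Wasserstein distance. It follows that $I$ is continuous and that the convergence in B is uniform. By A and Varadhan's lemma, the pair of empirical measures concentrates on the minimizers of
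\[
J(\mu,\nu)=\int V\,d\mu+\int W\,d\nu+\mathcal E(\mu)+\mathcal E(\nu)-I(\mu,\nu).
\]
As observed in \cite{Gu}, C shows that $J-\frac12\mathcal E(\mu)-\frac12\mathcal E(\nu)$ is convex. Also
\[
\mathcal E((1-s)\mu+s\mu')=(1-s)\mathcal E(\mu)+s\mathcal E(\mu')-s(1-s)\|\mu'-\mu\|^2 .
\]
Letting $s\downarrow0$, we see that a minimizer $(\mu,\nu)$ satisfies
\[
J(\mu',\nu')-J(\mu,\nu)\ge\tfrac12\|\mu'-\mu\|^2+\tfrac12\|\nu'-\nu\|^2
\]
for all $\mu',\nu'$ of finite energy. Thus the minimizer is unique, and Lemma \ref{lem:tail} locates its support. Adding this inequality to the corresponding one for $(\hat V,\hat W)$ gives
\[
\|\hat\mu-\mu\|^2+\|\hat\nu-\nu\|^2\le\int(V-\hat V)\,d(\hat\mu-\mu)+\int(W-\hat W)\,d(\hat\nu-\nu),
\]
which implies (\ref{lipschitz}). $\Box$

\subsection{Loop equations}
We write $f[a,a']=(f(a)-f(a'))/(a-a')$ for the divided difference of $f$.

\begin{lemma}\label{lem:loop}
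For each $\bV\in\mathcal U$ there is a unique probability measure $\gamma$ on $K^2$, with marginals $\mu$ and $\nu$, such that for all $f,g\in C^1(K)$
\begin{align}
\int(V'(a)-b)f(a)g(b)\,d\gamma(a,b)&=\iint f[a',a]\,g(b)\,d\mu(a')\,d\gamma(a,b),\label{loopA}\\
\int(W'(b)-a)f(a)g(b)\,d\gamma(a,b)&=\iint f(a)\,g[b',b]\,d\nu(b')\,d\gamma(a,b).\label{loopB}
\end{align}
The measure $\gamma$ is a weakly continuous function of $\bV$.
\end{lemma}

{\bf Proof}

Let $u_i$ and $v_j$ be orthonormal eigenvectors of $A$ and $B$, and put $\gamma_n=n^{-1}\sum_{i,j}|\langle u_i,v_j\rangle|^2\delta_{(x_i,y_j)}$. Its marginals are the empirical measures $\mu_n,\nu_n$, and $n^{-1}\Tr f(A)g(B)=\int f(a)g(b)\,d\gamma_n$. For polynomials $f$ and $g$,
\[
\sum_{i,j}\frac{\partial}{\partial A_{ij}}\big(f(A)g(B)\big)_{ij}=n^2\iint f[a',a]\,g(b)\,d\mu_n(a')\,d\gamma_n(a,b).
\]
Indeed, for $f(a)=a^l$ both sides equal $\sum_{s<l}\Tr A^s\,\Tr A^{l-1-s}g(B)$.

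Multiply by $\det\chi(A)$, where $0\le\chi\le1$ is smooth, supported in $(-L,L)$ and equal to $1$ on $[-L_0,L_0]$, and integrate by parts against (\ref{model}). By Lemma \ref{lem:tail}, the cutoff causes an error of at most $e^{-n}$ times a power of $n$. So (\ref{loopA}) holds in expectation for $\mu_n,\gamma_n$, up to $o(1)$. Since $\mu_n\to\mu$ in probability, it holds for any limit point $\gamma$ of $\mathbb E\gamma_n$. Polynomial approximation extends it to $C^1$ functions. The proof of (\ref{loopB}) is the same.

With $g(b)=b^l$, equation (\ref{loopA}) expresses $\int f(a)b^{l+1}d\gamma$, for smooth $f$, in the form $\int f_1(a)b^l\,d\gamma$, where $f_1$ is smooth and is determined by $f$, $V$ and $\mu$. By induction, $V$ and $\mu$ determine $\gamma$. Continuity follows from this uniqueness, from (\ref{lipschitz}) and from weak compactness. $\Box$

\section{An analytic curve}\label{sec:curve}

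Fix $\bV\in\mathcal U$. For $x,y\in\Omega\setminus K$ put
\[
Y(x)=V'(x)-G(x),\quad G(x)=\int\frac{d\mu(a)}{x-a},\qquad X(y)=W'(y)-\tilde G(y),\quad \tilde G(y)=\int\frac{d\nu(b)}{y-b}.
\]
We need four analytic functions of two variables, on the domains indicated:
\begin{align*}
H(x,y)&=\int\frac{d\gamma(a,b)}{(x-a)(y-b)}, && (\C\setminus K)\times(\C\setminus K),\\
F(x,y)&=V'(x)-y-\int\frac{V'[x,a]}{y-b}\,d\gamma, && \Omega\times(\C\setminus K),\\
\tilde F(x,y)&=W'(y)-x-\int\frac{W'[y,b]}{x-a}\,d\gamma, && (\C\setminus K)\times\Omega,\\
E(x,y)&=(V'(x)-y)(W'(y)-x)+1-\int V'[x,a]\,W'[y,b]\,d\gamma, && \Omega\times\Omega .
\end{align*}
Each commutes with complex conjugation. Each depends continuously on $\bV$, uniformly on compact subsets of its domain.

\begin{lemma}\label{lem:curve}
Wherever the functions involved are defined,
\begin{equation}\label{factor}
F=(Y(x)-y)(1-H),\qquad E=(X(y)-x)\,F,\qquad E=(Y(x)-y)\,\tilde F .
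\end{equation}
\end{lemma}

{\bf Proof}

Let $Q$ be the integral in the definition of $F$. In (\ref{loopA}) take $f=(x-a)^{-1}$ and $g=(y-b)^{-1}$. Writing $V'(a)=V'(x)-(x-a)V'[x,a]$ and $b=y-(y-b)$, we obtain
\[
(V'(x)-y)H-Q+G=GH,
\]
which is the first identity.

In (\ref{loopB}) take $f=V'[x,\cdot\,]$ and the same $g$. We have $af(a)=xf(a)-V'(x)+V'(a)$, and (\ref{loopA}) with $f=1$ gives $\int V'(a)g(b)\,d\gamma=y\tilde G-1$. The result is
\[
(X-x)\,Q=\int V'[x,a]\,W'[y,b]\,d\gamma-1-(V'(x)-y)\,\tilde G .
\]
Subtracting this from $(X-x)(V'(x)-y)$ gives the second identity. The third follows by exchanging the two matrices. $\Box$

\medskip
{\bf Remark:} For polynomial potentials, $E=0$ is the curve of \cite{St,Ey}, and (\ref{factor}) contains the known formula for the mixed resolvent $H$ (see \cite{EO}). For analytic potentials $E$ is not enough, because $Y(x)$ need not lie in $\Omega$. We use $F$ when $y\notin K$, and we use $E$, in which the jump of $F$ has been cancelled, when $y$ is near $K$.

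\medskip
Let $\Phi$ stand for either $E$ or $F$. Their two domains cover $\Omega\times\C$. By (\ref{factor}),
\begin{equation}\label{root}
\Phi(x,Y(x))=0\quad\text{whenever $x\in\Omega\setminus K$ and $(x,Y(x))$ is in the domain of $\Phi$.}
\end{equation}
For fixed $x_0\in\Omega$, the zeros of $\Phi(x_0,\cdot)$ are isolated. For $F$ this holds because $F\sim-y$ at infinity. For $E$ it follows from $E=(X-x_0)F$, since $\oint X\,dy=-2\pi i$ around $K$ and so $X$ is not constant.

A \emph{chart} is a choice of $\Phi$ together with a closed bidisc $\overline D\times\overline{D'}$ in its domain, such that $\Phi\ne0$ on $\overline D\times\partial D'$. Every point in the domain of $\Phi$ is the center of arbitrarily small charts. The Weierstrass polynomial $w(x,y)$ of a chart is the monic polynomial in $y$ whose roots are the zeros of $\Phi(x,\cdot)$ in $D'$. The power sums of these roots are $\frac1{2\pi i}\oint_{\partial D'}y^j\,\Phi_y/\Phi\,dy$. Hence the coefficients of $w$ are analytic near $\overline D$. A chart remains a chart for all nearby pairs, and $w$ depends continuously on the pair.

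\begin{theorem}\label{thm:finite}
For every $\bV\in\mathcal U$ the following statements hold, as do their analogues for $X$ and $\nu$.
\begin{enumerate}
\item The function $Y$ extends continuously from the upper half plane to $K$, with boundary values $Y_+$. The measure $\mu$ has the continuous density $\rho=\pi^{-1}\im Y_+$.
\item For each $x_0\in K$ there are an integer $k\ge1$ and a function $\eta$ analytic near $0$ such that $Y(x)=\eta((x-x_0)^{1/k})$ in an upper half disc centered at $x_0$.
\item The set $\{\rho>0\}$ is a finite union of open intervals. At each endpoint of each interval, $\rho$ vanishes like a positive rational power of the distance.
\item The density is real analytic on $\{\rho>0\}$.
\end{enumerate}
\end{theorem}

{\bf Proof of (1):} If $|Y(x)|\ge L+1$, then $F(x,Y(x))=0$ gives $|Y(x)|\le|V'(x)|+\max_{a\in K}|V'[x,a]|$. So $Y$ is bounded near $K$, and the bound is locally uniform in $\bV$.

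The cluster set of $Y$ at a point $x_0\in K$, taken from the upper half plane, is therefore nonempty, compact and connected. By (\ref{root}) it consists of zeros of $E(x_0,\cdot)$ or $F(x_0,\cdot)$, so it is countable. Hence it is a single point. This gives the continuous extension, and Stieltjes inversion gives the density.

\medskip
{\bf Proof of (2) and (3):} Take a chart centered at $(x_0,Y_+(x_0))$. On a small upper half disc, $Y$ is an analytic root of $w$. So (2) is Puiseux's theorem. For small $s>0$ it follows that
\[
\pi\rho(x_0+s^k)=\im\eta(s),\qquad \pi\rho(x_0-s^k)=\im\eta(e^{i\pi/k}s).
\]
Each right side is a convergent power series in $s$. Thus, on each side of $x_0$, either $\rho$ vanishes identically near $x_0$, or it is positive and asymptotic to $c|x-x_0|^{j/k}$ for some $c>0$ and $j\ge0$. Since $K$ is compact, (3) follows.

\medskip
{\bf Proof of (4):} Let $\rho(x_0)>0$ and $y_0=Y_+(x_0)$. For $x$ and $y$ in the upper half plane,
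\[
\frac{H(x,y)-H(\bar x,y)}{G(x)-G(\bar x)}=\frac{\int|x-a|^{-2}(y-b)^{-1}\,d\gamma}{\int|x-a|^{-2}\,d\gamma}.
\]
The right side is the Cauchy transform of a probability measure on $K$, so its modulus is at least $\im y/(|y|+L)^2$. Now let $x\to x_0$, with $y\ne y_0$. By the first identity in (\ref{factor}), the left side tends to $-F(x_0,y)/((y-y_0)(y-\bar y_0))$. Hence $y_0$ is a simple zero of $F(x_0,\cdot)$. By the implicit function theorem, $Y$ continues analytically across $x_0$. $\Box$

\medskip
{\bf Remark:} The passage from an equation with analytic coefficients to a finite number of cuts is the argument used in \cite{DKM} for a quadratic equation, and in \cite{Mc} for the cubic equation of a model with external source.

\section{Polynomial potentials}\label{sec:poly}

By a \emph{polynomial pair} we mean a pair of polynomials $(V,W)\in\mathcal U$ with $\deg V\ge3$ and $\deg W\ge2$. Nothing is assumed about their behavior outside $K$. For such a pair $E$ is a polynomial, and its leading coefficient in $y$ is constant. The identities (\ref{factor}) hold with $\Omega$ replaced by $\C$. In particular, every zero of $F(x,\cdot)$ is a zero of $E(x,\cdot)$ of at least the same multiplicity.

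\begin{lemma}\label{lem:simple}
For a polynomial pair, the roots of $E(x,\cdot)$ are simple for all but finitely many $x$.
\end{lemma}

{\bf Proof}

Let $W'(y)=cy^q+\cdots$. As $x\to+\infty$, the polynomial $u\mapsto x^{-1}\tilde F(x,x^{1/q}u)$ tends to $cu^q-1$. So $\tilde F(x,\cdot)$ has $q$ simple roots of size $x^{1/q}$. The remaining root $Y(x)$ of $E(x,\cdot)$ grows at least like $x^2$. The discriminant of $E$ is therefore a nonzero polynomial in $x$. $\Box$

\medskip
For a function $U$ analytic near $K$, define
\[
e_U(x,y)=U'(x)\,(W'(y)-x)-\int U'[x,a]\,W'[y,b]\,d\gamma(a,b).
\]
This would be the derivative of $E$ in the direction $U$ if $\gamma$ did not move. The next lemma bounds the effect of the motion of $\gamma$ by the weak seminorm $[U]$.

\begin{lemma}\label{lem:response}
Let $(V,W)$ be a polynomial pair and $U$ a real polynomial. Let $E_t,F_t$ belong to $(V+tU,W)$, for small real $t$. On each compact subset of $\C^2$,
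\begin{equation}\label{response}
|E_t-E-t\,e_U|\le C\,|t|\,[U]+C_U\,t^2,
\end{equation}
where $C$ does not depend on $U$. Moreover $F_t-F=O(t)$ on compact subsets of $\C\times(\C\setminus K)$.
\end{lemma}

{\bf Proof}

Apply (\ref{loopB}) with $f=a^j$ and $g=b^l$. By induction on $j$, each moment $\int a^jb^l\,d\gamma$ is a polynomial in the moments of $\nu$, with coefficients that depend on $W$ \emph{alone}. By (\ref{lipschitz}), $\|\nu_t-\nu\|\le|t|\,[U]$. Therefore
\[
\Big|\int a^jb^l\,d(\gamma_t-\gamma)\Big|\le C_{jl}\,|t|\,[U],
\]
with $C_{jl}$ independent of $U$. Now (\ref{response}) follows from
\[
E_t-E-t\,e_U=-\int\big(V'[x,a]+tU'[x,a]\big)\,W'[y,b]\,d(\gamma_t-\gamma).
\]
Finally, $F_t(\cdot,y)$ is the quotient of the polynomial $E_t(\cdot,y)$ by $X_t(y)-x$, and $X_t-X=O(t)$ on compact subsets of $\C\setminus K$. This proves the last assertion. $\Box$

\medskip
Fix $x_0\in K$. In a small punctured disc about $x_0$, the roots of $E(x,\cdot)$ are simple and fall into cycles under continuation around $x_0$. We call these cycles \emph{branches}. A branch of length $k$ has a parametrization
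\[
x=x_0+\zeta^k,\qquad y=\eta(\zeta),
\]
with $\eta$ analytic near $0$. The \emph{physical branch} $\fb$ is the one containing the root $Y(x)$ for $\im x>0$. We parametrize it so that $Y(x)=\eta((x-x_0)^{1/k})$ with the principal root.

Attach to each branch a polynomial $\varphi$ in $1/\zeta$ with no constant term, possibly zero, and define
\begin{equation}\label{ell}
\ell(f)=\sum_{\text{branches}}\ \Res_{\zeta=0}\ \varphi(\zeta)\,\frac{f(x,y)\,dx}{E_y(x,y)} .
\end{equation}

\begin{lemma}\label{lem:unbounded}
If $\varphi\ne0$ on the physical branch, then there is no constant $C$ such that $|\ell(e_U)|\le C\,[U]$ for all real polynomials $U$.
\end{lemma}

{\bf Proof}

Suppose there is such a constant. Taking real and imaginary parts, we get the same bound, with $2C$, for complex polynomials. Let $z=x_0+is$ with $s>0$ small, and let $U(x)=-\log(z-x)$. By Runge's theorem, $U$ is a uniform limit of polynomials on a thin rectangle around $K$. Both $\ell(e_U)$ and $[U]$ are continuous under this convergence. So (\ref{logbound}) gives
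\begin{equation}\label{slow}
\ell(e_U)=O(\log(1/s)),\qquad s\downarrow0 .
\end{equation}

On the other hand, $U'(x)=(z-x)^{-1}$ and $U'[x,a]=(z-x)^{-1}(z-a)^{-1}$, so that
\[
e_U(x,y)=1+\frac{\tilde F(z,y)}{z-x},\qquad \tilde F(z,y)=\frac{E(z,y)}{Y(z)-y}.
\]
Since $Y$ is bounded, the coefficients of the polynomial $\tilde F(z,\cdot)$ stay bounded as $s\downarrow0$. On each branch, apply the residue theorem in a fixed small disc $|\zeta|\le r$ to
\[
\varphi(\zeta)\,\frac{\tilde F(z,y)\,dx}{(z-x)\,E_y(x,y)} .
\]
The integrals over $|\zeta|=r$ are $O(1)$. Apart from $\zeta=0$, poles can occur only where $x=z$. At such a point $y$ is a simple root of $E(z,\cdot)$, and $\tilde F(z,y)=0$ unless $y=Y(z)$. This last case occurs exactly once, at $\zeta_s=(is)^{1/k}$ on the physical branch. There $\tilde F=-E_y$, so the residue is $\varphi(\zeta_s)$. Consequently
\[
\ell(e_U)=-\varphi(\zeta_s)+O(1).
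\]
Since $|\varphi(\zeta_s)|\ge c\,s^{-1/k}$ for small $s$, this contradicts (\ref{slow}). $\Box$

\section{The genericity problem}\label{sec:problem}

Theorem \ref{thm:finite} allows the density to vanish inside its support, and to vanish with exponents other than $1/2$. Such singular behavior does occur \cite{KM,DG}. In this section and the next, $\mathcal S$ denotes either the whole space $\mathcal U$, or the slice of $\mathcal U$ on which $W$ is a fixed polynomial of degree at least $2$. In both cases polynomial pairs are dense in $\mathcal S$.

\begin{problem}
Show that $\mu$ is regular for all pairs in an open and dense subset of $\mathcal S$.
\end{problem}

For a chart, let $\Delta(x)$ be the discriminant of $w(x,\cdot)$, with $\Delta=1$ if $w$ has degree $0$ or $1$. For a polynomial pair, $\Delta\not\equiv0$ by Lemma \ref{lem:simple}. We call a polynomial pair $\bV\in\mathcal S$ \emph{stable} if each point $(x_0,Y_+(x_0))$, $x_0\in K$, is the center of a chart with the following property:
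\begin{equation}\label{stable}
\text{for all pairs in $\mathcal S$ close to $\bV$, the discriminant vanishes at no more than one point of $\overline D$.}
\end{equation}
The Weierstrass polynomial of a smaller chart with the same $\Phi$ divides that of the larger one. So (\ref{stable}) is preserved when the chart is shrunk.

\begin{lemma}\label{lem:dense}
Stable pairs are dense in $\mathcal S$.
\end{lemma}

{\bf Proof}

Take a polynomial pair $\bV_0$ in a given open subset of $\mathcal S$. Choose $M$ so that $|Y_+|\le M$ on $K$ for all pairs near $\bV_0$. Cover $K\times\{|y|\le M\}$ by the interiors $D_i\times D_i'$ of finitely many charts for $\bV_0$, with discriminants $\Delta_i\ne0$ on $\partial D_i$. In a small open neighborhood $\mathcal N$ of $\bV_0$ these remain charts, the $\Delta_i$ remain nonzero on $\partial D_i$, and the number of zeros of $\Delta_i$ in $D_i$, counted with multiplicity, is constant.

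Let $N(\bV)$ be the sum over $i$ of the number of \emph{distinct} zeros of $\Delta_i$ in $D_i$. This function is bounded on $\mathcal N$. By Hurwitz's theorem it is lower semicontinuous. So the set where it attains its maximum is open and nonempty, and contains a polynomial pair $\bV$.

Under a small change of $\bV$, each zero of each $\Delta_i$ gives rise to at least one nearby zero. By maximality it gives rise to exactly one, and there are no other zeros. Every point $(x_0,Y_+(x_0))$ lies in some $D_i\times D_i'$, and a small enough chart centered there, with the same $\Phi$, satisfies (\ref{stable}). $\Box$

\medskip
Let $\bV$ be stable, $x_0\in K$ and $y_0=Y_+(x_0)$. We shrink the chart in (\ref{stable}) so that $y_0$ is the only root of $w(x_0,\cdot)$, and so that $E(x,\cdot)$ has simple roots for $x\in\overline D\setminus\{x_0\}$. The roots of $w$ then form a union of branches, which includes the physical branch. Objects belonging to a nearby pair $\hat\bV\in\mathcal S$ carry a hat. We let $\delta$ be the supremum of $|\hat\Phi-\Phi|$ on a fixed compact neighborhood of the bidisc.

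\begin{lemma}\label{lem:deform}
Let $(x_0+\zeta^k,\eta(\zeta))$ be a branch formed by roots of $w$, and let $r^k$ be half the radius of $D$. For $\hat\bV$ near $\bV$ there are a point $\hat x$, independent of the branch, and a function $\hat\eta$ analytic on $|\zeta|\le r$, such that
\[
\hat w\big(\hat x+\zeta^k,\hat\eta(\zeta)\big)=0,\qquad |\hat x-x_0|+\max_{|\zeta|\le r}|\hat\eta-\eta|=O(\delta).
\]
The roots of $\hat w(x,\cdot)$ are simple for $x\in D\setminus\{\hat x\}$. For $|\zeta|=r$, the value $\hat\eta(\zeta)$ is the root nearest to $\eta(\zeta)$.
\end{lemma}

{\bf Proof}

The coefficients of $\hat w-w$ are $O(\delta)$. If $w$ has degree one, take $\hat x=x_0$. Otherwise $\Delta$ has a zero of some order $m\ge1$ at $x_0$. Then $\hat\Delta$ has $m$ zeros in $D$, and by (\ref{stable}) they all lie at one point $\hat x$. Moreover
\[
m(\hat x-x_0)=\frac1{2\pi i}\oint_{|x-x_0|=r^k}(x-x_0)\Big(\frac{\hat\Delta'}{\hat\Delta}-\frac{\Delta'}{\Delta}\Big)dx=O(\delta).
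\]

Near the circle $|\zeta|=r$ the root $\eta(\zeta)$ is simple. So there is a unique nearby root $\hat\eta(\zeta)$ of $\hat w(\hat x+\zeta^k,\cdot)$. It is analytic and single valued near the circle, and $\hat\eta-\eta=O(\delta)$ there. All roots are simple for $0<|\zeta|\le r$, so $\hat\eta$ continues to a single valued function on this punctured disc. It is bounded, so the singularity at $0$ is removable. The maximum principle completes the proof. $\Box$

\section{A regularity theorem for stable pairs}\label{sec:regular}

Together with Lemma \ref{lem:dense}, the following theorem solves the Genericity Problem.

\begin{theorem}\label{thm:regular}
Let $\bV\in\mathcal S$ be stable.
\begin{enumerate}
\item Let $x_0\in K$ and $\rho(x_0)=0$. Then the physical branch at $x_0$ is invariant under complex conjugation. Either it has $k=1$, or it has $k=2$ and $\eta'(0)\ne0$.
\item For all pairs in a neighborhood of $\bV$ in $\mathcal S$, the measure $\mu$ is regular and has the same number of cuts. The endpoints of the cuts depend continuously on the pair.
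\end{enumerate}
\end{theorem}

{\bf Proof of (1):} The center $(x_0,y_0)$ of the chart is real, so $w$ commutes with conjugation. Hence $\eta^*(\zeta)=\overline{\eta(\bar\zeta)}$ parametrizes a branch $\fb^*$ formed by roots of $w$. If the assertion fails, we are in one of three cases. In each we choose functions $\varphi$ on $\fb$ and $\varphi^*$ on $\fb^*$, and we attach zero to every branch not mentioned.
\begin{itemize}
\item[(i)] Either $k\ge3$, or $k=2$ and $\eta'(0)=0$. We use only $\fb$. If $k=2$, take $\varphi=1/\zeta$. If $k\ge3$, take $\varphi=c_1/\zeta+c_2/\zeta^2\ne0$ with $c_1\eta'(0)+c_2\eta''(0)=0$.
\item[(ii)] $k=2$, $\eta'(0)\ne0$ and $\fb^*\ne\fb$. Take $\varphi=1/(\eta'(0)\zeta)$ and $\varphi^*=-1/(\overline{\eta'(0)}\,\zeta)$.
\item[(iii)] $k=1$ and $\fb^*\ne\fb$. Take $\varphi=1/\zeta$ and $\varphi^*=-1/\zeta$. Here $\eta'(0)$ is real, because $\im\eta(s)=\pi\rho(x_0+s)$ has a minimum at $s=0$.
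\end{itemize}
In all three cases
\begin{equation}\label{res1}
\sum_{\text{branches}}\Res_{\zeta=0}\varphi\,d\eta=0 .
\end{equation}
Let $\ell$ be the corresponding functional (\ref{ell}).

Fix a real polynomial $U$ and apply Lemma \ref{lem:deform} to the pair $(V+tU,W)$, which lies in $\mathcal S$ for small $t$. Write $x_t,\eta_t$ for $\hat x,\hat\eta$. Lemma \ref{lem:response} gives $\delta=O(t)$ and $E_t-E=O(t)$. Whether the chart uses $E$ or $F$, we have $E_t(x_t+\zeta^k,\eta_t(\zeta))=0$. Taylor expansion at $(x,y)=(x_0+\zeta^k,\eta(\zeta))$ gives
\[
(E_t-E)+E_x\,(x_t-x_0)+E_y\,(\eta_t-\eta)=O(t^2).
\]
Along a branch, $E_x\,dx+E_y\,d\eta=0$. Therefore, on $|\zeta|=r$,
\[
\frac{(E_t-E)\,dx}{E_y}=(x_t-x_0)\,d\eta-(\eta_t-\eta)\,dx+O(t^2)\,d\zeta .
\]
Since $E_y\ne0$ for $0<|\zeta|\le r$, the residues in $\ell(E_t-E)$ are integrals over this circle. Using (\ref{res1}), we find
\begin{equation}\label{res2}
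\ell(E_t-E)=-\sum_{\text{branches}}\Res_{\zeta=0}\varphi\,(\eta_t-\eta)\,dx+O(t^2).
\end{equation}

The sum in (\ref{res2}) is zero. In cases (i) and (ii) this is because $dx=k\zeta^{k-1}d\zeta$, while the poles of $\varphi$ and $\varphi^*$ have order at most $k-1$. In case (iii) the sum equals $\eta_t(0)-\eta_t^*(0)$, where $\eta_t^*$ is the deformation of $\eta^*$. The function $\eta-\eta^*$ has an isolated zero at $0$. By Hurwitz's theorem, $\eta_t-\eta_t^*$ has an isolated zero $\zeta$ near $0$. The Weierstrass polynomial of the perturbed pair then has a multiple root over $x_t+\zeta$. By Lemma \ref{lem:deform} this forces $\zeta=0$, as required.

Thus $\ell(E_t-E)=O(t^2)$. Insert (\ref{response}), divide by $|t|$ and let $t\to0$. We obtain $|\ell(e_U)|\le C\,[U]$, with $C$ independent of $U$. This contradicts Lemma \ref{lem:unbounded}.

\medskip
{\bf Proof of (2):} We describe $\hat\rho$ on a fixed interval about each point $x_0\in K$, for all $\hat\bV$ near $\bV$. Let $D^+$ be the upper half of $D$. By (\ref{root}), $\hat Y$ takes no value in $\partial D'$ on $D^+$. By continuity in the pair, it takes a value in $D'$ at some point of $D^+$. So $\hat Y(D^+)\subset D'$, and $\hat Y$ is a root of $\hat w$ throughout $D^+$.

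If $\rho(x_0)>0$, we take $\overline{D'}$ inside the upper half plane. Then $\hat\rho>0$ on $D\cap\R$.

Suppose that $\rho(x_0)=0$. By symmetry, $\hat x$ is real. On the upper half of the disc $|x-\hat x|\le r^k$, both $\hat Y(x)$ and $\hat\eta((x-\hat x)^{1/k})$ are simple roots of $\hat w$. At $x=\hat x+ir^k$ both are close to the simple root $Y(x_0+ir^k)$, so they agree there. Hence they agree on the whole half disc. By (1), $\overline{\eta(\bar\zeta)}=\eta(\pm\zeta)$, with the plus sign if $k=1$. The last assertion of Lemma \ref{lem:deform} shows that $\hat\eta$ has the same symmetry.

If $k=1$, then $\hat\eta$ is real on the real axis, and $\hat\rho=0$ for $|x-\hat x|<r$. If $k=2$, then $\hat\eta$ is real on the real axis or on the imaginary axis. So for $|x-\hat x|<r^2$, the density vanishes on one side of $\hat x$, and on the other side
\[
\hat\rho(x)=\frac{|x-\hat x|^{1/2}}{\pi}\,\left|\frac{\hat\eta(\zeta)-\hat\eta(-\zeta)}{2\zeta}\right|,\qquad \zeta^2=x-\hat x .
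\]
For $\eta$ itself, the quotient has no zero in $|\zeta|\le r$, since $\eta'(0)\ne0$ and the two roots are distinct for $\zeta\ne0$. The same is then true for $\hat\eta$. So $\hat x$ is a square root endpoint, and it is the only endpoint in this interval. As the unique zero of $\hat\Delta$ in $D$, it depends continuously on $\hat\bV$.

Finitely many of these intervals cover $K$, and (2) follows. $\Box$

\medskip
{\bf Remark:} Case (iii) covers the interior zeros of even order familiar from one-matrix models. Case (i) covers edges of higher order and cube root cusps. Case (ii) covers interior square root zeros such as that of \cite{DG}.

\section{The limiting eigenvalue densities of coupled random matrices}\label{sec:results}

We now return to the measure (\ref{model}) and collect the results.

\begin{theorem}\label{thm:main}
Let $V$ and $W$ be real analytic on $\R$ and satisfy (\ref{growth}).
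\begin{enumerate}
\item The empirical eigenvalue measures of $A$ and $B$ converge in probability to measures $\mu$ and $\nu$, each supported on finitely many compact intervals. Their densities are continuous, are real analytic where positive, and have finitely many zeros on their supports. On each side of each zero they have convergent Puiseux expansions.
\item The neighborhood $\mathcal U$ of $(V,W)$ defined in Section \ref{sec:limit} has an open and dense subset on which both limiting measures are regular. On this subset the numbers of cuts are locally constant and the endpoints are continuous.
\item For all $R,\epsilon>0$ there are real polynomials $p,q$, with $|p|,|q|<\epsilon$ on $[-R,R]$ and $p,q>-\epsilon$ on $\R$, such that both limiting measures of the model (\ref{model}) with potentials $V+p$ and $W+q$ are regular. If $W$ is a polynomial, the limiting measure of $A$ can be made regular with $q=0$.
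\end{enumerate}
\end{theorem}

{\bf Proof}

Part (1) follows from Lemmas \ref{lem:tail} and \ref{lem:limit} and Theorem \ref{thm:finite}. For (2), Lemma \ref{lem:dense} and Theorem \ref{thm:regular}, with $\mathcal S=\mathcal U$, give an open dense set on which $\mu$ has the stated properties. Exchanging the matrices gives one for $\nu$. Let $\mathcal R$ be their intersection.

For (3) we may assume $\epsilon<1$. Choose $C_0$ so that (\ref{confine}) holds with $C_0-1$ in its place, and choose $L\ge R$. Since $\mathcal R$ is open and dense, there are polynomials $p_0,q_0$ of norm less than $\epsilon$ in $\mathcal A$ such that $(V+p_0,W+q_0)\in\mathcal R$. Let $a_0$ be the semimajor axis of $\Omega$. Choose $a_0<a_1<a_2$ so that $|p_0|,|q_0|<\epsilon$ on $[-a_2,a_2]$, and put
\[
p(x)=p_0(x)+(x/a_1)^{2j},\qquad q(y)=q_0(y)+(y/a_1)^{2j}.
\]
As $j\to\infty$ these converge to $p_0,q_0$ in $\mathcal A$, and for large $j$ they exceed $-\epsilon$ on $\R$. For such $j$ the pair $(V+p,W+q)$ lies in $\mathcal R$ and satisfies (\ref{confine}) on $\R$. By Lemma \ref{lem:tail}, its restricted and unrestricted models have the same limits. If $W$ is a polynomial, the same argument on the slice with $W$ fixed proves the last assertion. $\Box$

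\medskip
{\bf Remark:} The genericity in Theorem \ref{thm:main} is topological, and the proof does not bound the degrees of $p$ and $q$. For one matrix, \cite{KM} also shows that along the family $V/c$ the singular values of $c>0$ are isolated. We do not prove the corresponding statement for two matrices, nor generic regularity among polynomials of prescribed degrees.

\end{document}
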